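# Regularity of quasiconformal maps on rigid Carnot groups and flag manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quasiconformal homeomorphism between open subsets of a rigid Carnot group is real analytic on a dense open set. We then prove the Regularity Conjecture of Kleiner, Müller and Xie for all rigid nilradicals of parabolic subgroups of real simple Lie groups, including all rigid Iwasawa groups. On the corresponding flag manifolds, every quasiconformal map between domains is induced by an automorphism of the Lie algebra.

## 1. Introduction

Ciatti and Cowling [CiC] determined the derivations of an Iwasawa algebra $\mathfrak n$ that preserve its root spaces. One of their motives was that the Pansu derivative of a quasiconformal map is an automorphism of $\mathfrak n$, so that algebraic restrictions should make such maps rigid. For smooth maps this is well understood [Y, CDKR, OW]. The obstacle is that a quasiconformal map has only measurable derivatives, and only in horizontal directions.

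A Carnot group is *rigid* if the Lie algebra $\mathfrak g$ of its polynomial contact vector fields, its Tanaka prolongation, is finite dimensional. The following problem goes back to Pansu [P] and Ottazzi–Warhurst [OW].

**Regularity Conjecture** (Kleiner–Müller–Xie [KMX1]). *Quasiconformal homeomorphisms between open subsets of a rigid Carnot group are smooth.*

The best previous results are of two kinds.

* **Extra regularity is assumed.** The conclusion holds for $C^2$ maps [OW], and for $C^1$ or Euclidean bi-Lipschitz maps (Lelmi [L]). Austin [A] treated $C^1$ maps of the $(2,3,5)$ group.
* **The group is special.** The conjecture holds when all graded automorphisms are conformal [P, CaC]. It passes to products and holds for certain complexified groups [KMX1]. Kleiner, Müller and Xie [KMX3] proved it for the Iwasawa groups of $SL_n(\mathbb R)$, $n\ge4$, and their complex and quaternionic analogues. As they report, Cowling had treated $SL_n(\mathbb R)$ under a non-oscillation hypothesis.

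To my knowledge, it was not known whether a quasiconformal map of a general rigid group must be smooth anywhere.

**Theorem A.** *Let $N$ be any rigid Carnot group and $f:U\to U'$ a quasiconformal homeomorphism between open subsets of $N$. Then $f$ is a real-analytic local diffeomorphism on a dense open subset of $U$. This subset contains every point at which the Pansu derivative has an invertible essential limit.*

Next let $\mathfrak g=\bigoplus\mathfrak g_j$ be a real simple Lie algebra, graded by a parabolic subalgebra $\mathfrak p=\mathfrak g_{\ge0}$. Let $G$ be the identity component of $\operatorname{Aut}(\mathfrak g)$ and $\mathcal X$ the flag manifold of $G$-conjugates of $\mathfrak p$. Let $\widehat G\subset\operatorname{Aut}(\mathfrak g)$ be the subgroup preserving $\mathcal X$. The Carnot group $N=\exp\mathfrak g_{<0}$ is an open cell in $\mathcal X$, and its translates are the charts in which we define local quasiconformality.

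By Yamaguchi's theorem [Y], $\mathfrak g$ is the prolongation of $N$, except when the complexified grading has simple factors of depth one, of contact type, or of type $(A_n,\{1,i\})$ or $(C_n,\{1,n\})$. In the exceptional cases $N$ is not rigid.

**Theorem B.** *If $N=\exp\mathfrak g_{<0}$ is rigid, then every locally quasiconformal homeomorphism between connected open subsets of $\mathcal X$ is the restriction of an element of $\widehat G$.*

This proves the Regularity Conjecture for all these groups, and by [KMX1] for their products. It covers the Iwasawa groups of all noncompact simple Lie algebras except the nonrigid ones, namely $\mathfrak{so}(n,1)$, $\mathfrak{su}(n,1)$, and $\mathfrak{sl}_3$ and $\mathfrak{sp}_4$ over $\mathbb R$ or $\mathbb C$. It also covers the $(2,3,5)$ group and the free step-two groups of rank at least three. Combined with the theorem of Cowling and Ottazzi for smooth maps [CO], it shows that global quasiconformal maps of these groups are affine. So Xie's bi-Lipschitz conjecture (see [KMX1]) holds for them too.

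I do not prove the full conjecture: for a general rigid group, a nowhere dense singular set is not excluded.

**Method.** We blow up where the distortion is almost maximal. There convexity gives a one-sided energy inequality, which shows that the deviation from a fixed linear map can grow only *slowly* as the scale shrinks. Rigidity shows that a deviation from smooth contact maps can only appear by growing *quickly*. Together these facts give Theorem A. Theorem B is then a unique continuation problem, which we solve using Lie algebra cohomology.

The use of extreme points is inspired by the theory of differential inclusions [Ki]. The compactness arguments follow the usual pattern of $\varepsilon$-regularity theory. Section 5 adapts the use of differential forms in [KMX1, KMX3]. Section 6 uses the classical device of shrinking supports by commutators.

## 2. Preliminaries

Let $N$ be rigid, with identity $o$, Lie algebra $\mathfrak n=V_1\oplus\dots\oplus V_s$, dilations $\delta_r$, homogeneous dimension $\nu$, and graded automorphism group $G_0$. Write $B(x,r)$ for Carnot–Carathéodory balls and $B_r=B(o,r)$. Elements of $\mathfrak n$ act as left-invariant vector fields, and $\nabla$ is the horizontal gradient. For a map $\phi$ put
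$$\phi_{x,r}(y)=\delta_{1/r}\big(\phi(x)^{-1}\phi(x\,\delta_ry)\big).$$

We use the following standard facts [P, HK, KMX1]. Local quasiconformality is equivalent to local quasisymmetry. A quasiconformal map $\phi$ lies in $W^{1,p}_{\rm loc}$ for some $p>\nu$. For almost every $x$, the maps $\phi_{x,r}$ converge locally uniformly as $r\to0$ to the Pansu derivative $D\phi(x)\in G_0$, which gives the weak horizontal derivatives. The change of variables formula holds with $J=|\det D\phi|$, and $|D\phi|^\nu/J$ is essentially bounded. Here $|\cdot|$ is the Hilbert–Schmidt norm on $V_1$.

Write
$$\phi(x)=x\exp w(x),\qquad w=w_1+\dots+w_s,\qquad a=D\phi|_{V_1}-I.$$
Then $|J-1|\le C(|a|+|a|^\nu)$. For $X\in V_1$, the formula for the derivative of $\exp$ gives
$$e^{-\operatorname{ad}w}X+\frac{1-e^{-\operatorname{ad}w}}{\operatorname{ad}w}Xw=X+aX,$$
that is,
$$Xw=[w,X]+\frac{\operatorname{ad}w}{1-e^{-\operatorname{ad}w}}\,aX.\tag{1}$$
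Let $Lw(X)$ be the projection of $Xw-[w,X]$ to $V_2\oplus\dots\oplus V_s$. When $|w|\le1$, equation (1) yields
$$\nabla w_1=a,\qquad|\nabla w_j|\le C(|w_{j-1}|+|a|),\qquad|Lw|\le C|w||a|.\tag{2}$$

Identify vector fields with $\mathfrak n$-valued functions by left translation. Then $Lv=0$ is the equation of contact fields. A field $v$ has degree $d$ if each $v_j$ is a homogeneous polynomial of degree $d+j$. This grades $\mathfrak g$. The part $\mathfrak g_{<0}$ consists of the right-invariant fields, and $\mathfrak g_{\ge0}$ of the fields vanishing at $o$. Give $\mathfrak g$ a Euclidean norm making the grading orthogonal.

**Lemma 1.** *If $Lw_k\to0$ in the sense of distributions on a connected open set, then $w_k-v_k\to0$ in the same sense for some $v_k\in\mathfrak g$. In particular, every distributional solution of $Lw=0$ lies in $\mathfrak g$.*

*Proof.* Let $w^\mu$ be a coordinate of the $V_j$-component of $w$, and let $X_i\in V_1$. Give the operator $w\mapsto X_1\cdots X_qw^\mu$ degree $q-j$. Evaluation at $o$ pairs the left-invariant operators of degree $d$ perfectly with the polynomial fields of degree $d$. The annihilator of the operators that factor through $L$ is $\mathfrak g_d$, which vanishes for large $d$. So every operator of large degree factors through $L$.

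A Euclidean derivative of order $q$ in exponential coordinates is a combination, with polynomial coefficients, of products of at least $q$ horizontal derivatives [FS, Ch. 1]. Hence all Euclidean derivatives of $w_k$ of some order $q$ tend to zero. It follows that $w_k-p_k\to0$ for polynomials $p_k$ of degree less than $q$. Then $Lp_k\to0$, so by finite dimensionality the distance from $p_k$ to $\mathfrak g$ tends to zero. ∎

Differences of maps are taken in exponential coordinates, and $\|\cdot\|$ is the supremum norm on $B_1$. Let $e^v$ be the time-one flow of $v\in\mathfrak g$. For $|v|\le c_0$, with $c_0$ small, these are analytic contact embeddings of $B_3$. They form a local Lie group containing the small left translations. Writing vector fields in coordinates, we have
$$\|e^u-e^v-(u-v)\|_{C^1(B_2)}\le C(|u|+|v|)|u-v|,\qquad \|e^u-e^v\|\asymp|u-v|.\tag{3}$$

## 3. Proof of Theorem A

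Fix a distortion function $\eta$. Let $\mathcal Q$ be the class of $\eta$-quasisymmetric embeddings $\phi:B_1\to N$ with $\phi(o)=o$.

Choose $\chi_0,\dots,\chi_m\in C_c^\infty(B_1)$ such that $\int\chi_0=1$ and
$$v\mapsto\Big|\int\chi_0v\Big|+\sum_i\Big|\int\chi_i\nabla v_1\Big|\quad\text{is a norm on }\mathfrak g.\tag{4}$$
This is possible because $\nabla v_1=0$, $Lv=0$ and $\int\chi_0v=0$ force $v=0$, layer by layer. Put $F(a)=|a|^2+|a|^\nu$ and
$$E(\phi)=\int_{B_1}F(a)+\sum_i\Big|\int\chi_ia\Big|,\qquad b(\phi)=\min_{|v|\le c_0}\|\phi-e^v\|.$$

**Lemma 2.** *If $\phi_k\in\mathcal Q$ and $E(\phi_k)\to0$, then $\|\phi_k-\mathrm{id}\|\to0$.*

*Proof.* By quasisymmetry, $\phi_k(B_1)$ contains a ball of radius comparable to its diameter. Its volume $\int J_k$ is bounded. So the maps are bounded and, again by quasisymmetry, uniformly equicontinuous. By (1), any uniform limit satisfies $Xw=[w,X]$ and $w(o)=0$. Hence $w=0$, layer by layer. ∎

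### Slow growth

Fix a constant $C_0$ and a linear functional $\ell$. The one-sided condition is
$$F(a)\le C_0(J-1)+\ell(a)\quad\text{a.e.}\tag{$*$}$$
It passes from $\phi$ to all the maps $\phi_{x,r}$.

**Lemma 3.** *There is $C_1$, independent of $\rho\in(0,\frac14]$, with the following properties. Let $\phi\in\mathcal Q$ satisfy $(*)$.*

1. *If $\|\phi-\mathrm{id}\|$ is small enough, then $E(\phi_{o,\rho})\le C_\rho\|\phi-\mathrm{id}\|$.*
2. *If $E(\phi)$ is small enough, depending on $\rho$, then $E(\phi_{o,\rho})\le C_1E(\phi)$.*

*Proof.* Fix $0\le\psi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and write $\chi^\rho=\rho^{-\nu}\chi\circ\delta_{1/\rho}$. By $(*)$,
$$E(\phi_{o,\rho})\le C\Big|\int\psi^\rho(J-1)\Big|+C\Big|\int\psi^\rho a\Big|+\sum_i\Big|\int\chi_i^\rho a\Big|.\tag{5}$$
These test functions are supported in $B_{1/2}$, and their $L^1$ norms do not depend on $\rho$. When $\phi$ is close to the identity, $\phi(B_1)\supset B_{1/2}$ by degree theory.

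For such a test function $\chi$ we have $\int\chi a=-\int w_1\otimes\nabla\chi$ and
$$\int\chi(J-1)=\int_{\phi(B_1)}(\chi\circ\phi^{-1}-\chi).$$
This proves part 1.

For part 2, fix $\rho$ and take a sequence $\phi_k$ with $0<E_k=E(\phi_k)\to0$. The case $E=0$ is trivial. It suffices to show that, along a subsequence, $\limsup E((\phi_k)_{o,\rho})/E_k$ is bounded independently of $\rho$ and of the sequence.

Write $w^k$ for the function $w$ of $\phi_k$. By Lemma 2, $w^k\to0$ uniformly. After composing with left translations tending to the identity, we may assume $\int\chi_0w^k=0$. Indeed, translation by $\exp y$ changes $w_j$ by $y_j$ plus a term involving only $y_1,\dots,y_{j-1}$ and vanishing with them. So we can solve for $y$ successively. This changes neither $a_k$ nor $J_k$.

By (2) and the Poincaré inequality [J], applied layer by layer,
$$\|w^k\|_{W^{1,2}(B_1)}\le C\sqrt{E_k},\qquad\|Lw^k\|_{L^1(B_1)}\le CE_k.$$
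By Rellich compactness, a subsequence of $w^k/\sqrt{E_k}$ converges in $L^2_{\rm loc}$. The limit solves $Lw=0$, so it lies in $\mathfrak g$. Its norm (4) is zero, because $|\int\chi_ia_k|\le E_k$. Thus $w^k=o(\sqrt{E_k})$ in $L^2_{\rm loc}$. Since also $w^k\to0$ uniformly,
$$|w^k|^2+|w^k||a_k|+|w^k||a_k|^\nu=o(E_k)\quad\text{in }L^1_{\rm loc}.\tag{6}$$

In particular $L(w^k/E_k)\to0$. By Lemma 1 and (4), a subsequence of $w^k/E_k$ converges in distributions to some $v\in\mathfrak g$ with $|v|\le C$. Hence $E_k^{-1}\int\chi a_k\to\int\chi\nabla v_1$. By change of variables, Taylor's formula and (6),
$$\int\chi(J_k-1)=\int(\chi-\chi\circ\phi_k)J_k=-\int d\chi(w^k)+o(E_k)=E_k\int\chi\operatorname{div}v+o(E_k).$$
Both limiting integrals are at most $C\|\chi\|_{L^1}$ in size. Now apply (5). ∎

### Fast growth

The next lemma does not use $(*)$.

**Lemma 4.** *There is $C_2$, independent of $\rho\in(0,\frac14]$, with the following property. If $\phi\in\mathcal Q$ and $E(\phi)$ is small enough, depending on $\rho$, then*
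$$b(\phi)\le C_2\,\rho\sup_{x\in\overline B_{1-\rho}}b(\phi_{x,\rho}).$$

*Proof.* For $y\in B_2$, the map $z\mapsto y\,\delta_\rho z$ is $C'\rho$-Lipschitz on $B_2$ in coordinates, with $C'$ independent of $\rho$. Set $C_2=4C'$.

Suppose the inequality fails for a sequence with $E(\phi_k)\to0$. Then $0<b_k=b(\phi_k)\to0$, and the minimizers $v_k$ tend to zero. Pass to a subsequence along which $h_k=(\phi_k-e^{v_k})/b_k$ has a weak-* limit $h$ in $L^\infty$.

The contact maps $e^{-v_k}\circ\phi_k$ equal $\mathrm{id}+b_kh_k+o(b_k)$ uniformly, and their horizontal derivatives tend to $I$ in $L^1$. By (2), their functions $w$ satisfy $\|Lw\|_{L^1}=o(b_k)$. Hence $h$, as a vector field, solves $Lh=0$ and lies in $\mathfrak g$.

Replace $v_k$ by $v_k+b_kh$ and redefine $h_k$ accordingly. By (3), the new $h_k$ are bounded and tend weak-* to zero. By the definition of $b_k$, we still have $\|h_k\|\ge1$.

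Choose $y_k\in B_1$ with $|h_k(y_k)|\ge\frac34$. Since the metric is geodesic, $y_k\in B(x_k,\rho)$ for some $x_k\in\overline B_{1-\rho}$. We may assume $x_k\to x$. By assumption, $b((\phi_k)_{x_k,\rho})<b_k/(C_2\rho)$. Scaling back a minimizer gives $u_k\to0$ in $\mathfrak g$ with
$$|\phi_k-e^{u_k}|\le b_k/4\quad\text{on }B(x_k,\rho).$$

Thus $g_k=(e^{u_k}-e^{v_k})/b_k$ satisfies $|h_k-g_k|\le\frac14$ on that ball. In particular $g_k$ is bounded there. By (3) and finite dimensionality, a subsequence converges uniformly on $B_1$ to some $g\in\mathfrak g$. Since $h_k$ tends weak-* to zero, $|g|\le\frac14$ on $B(x,\rho)$. Therefore $|h_k(y_k)|\le\frac12+o(1)$, a contradiction. ∎

### Combining the two estimates

**Proposition 5.** *There is $\varepsilon=\varepsilon(N,\eta,C_0,\ell)>0$ with the following property. Suppose $\phi:B_3\to N$ is $\eta$-quasisymmetric, satisfies $(*)$, and $\sup_{B_3}|\phi-\mathrm{id}|\le\varepsilon$. Then $\phi$ is an analytic diffeomorphism near $o$.*

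*Proof.* Fix $\rho\le\frac14$ with $C_1\le\rho^{-1/4}$ and $C_2\rho\le\rho^{1/2}$. Constants may now depend on $\rho$. Using Lemma 2, fix $\tau>0$ so small that $E\le\tau$ implies $b\le1$ and all the smallness hypotheses of Lemmas 3 and 4.

Write $\phi^{x,j}=\phi_{x,\rho^j}$, and call $(x,j)$ *good* if $E(\phi^{x,j})\le\tau$. We claim that
$$(x,j)\text{ is good whenever }j\ge1\text{ and }d(o,x)\le1+\rho^{j/2}.\tag{7}$$

Let $q$ be a large integer, chosen below. By Lemma 3(1), we can take $\varepsilon$ so small that (7) holds for $j\le2q$, and also
$$\|\phi^{x,q}-\mathrm{id}\|\le\rho^{q/2}\quad\text{for }x\in\overline B_{3/2}.$$
Suppose (7) fails. Let $(x,n)$ be a counterexample with $n$ minimal, so that $n>2q$.

For $1\le i<n$ put $m_i=\min(n,2i)-1$. If $y\in B(x,\rho^i)$ and $i\le j\le m_i$, then
$$d(o,y)\le1+\rho^{n/2}+\rho^i\le1+\rho^{j/2},$$
so $(y,j)$ is good. Iterating Lemma 4 over nested balls gives $b_i:=b(\phi^{x,i})\le\rho^{(m_i-i)/2}$. Hence
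$$\sum_{i=q}^{n-q}b_i\le C\rho^{q/2}.\tag{8}$$

Since $\phi^{x,i}$ fixes $o$, evaluating (3) at $o$ shows that the $\mathfrak g_{<0}$-part of a minimizer for $b_i$ is $O(b_i)$. So there are $v_i\in\mathfrak g_{\ge0}$ with $|v_i|\le c_0$ and $\|\phi^{x,i}-e^{v_i}\|\le Cb_i$.

The rescaling $e^v\mapsto\delta_{1/\rho}\,e^v\delta_\rho$ multiplies the degree $d$ part of $v$ by $\rho^d$. It therefore does not increase norms in $\mathfrak g_{\ge0}$. Comparing consecutive scales by (3), we get
$$|v_{i+1}|\le|v_i|+C(b_i+b_{i+1}).$$
Also $|v_q|\le C\rho^{q/2}$. With (8), this gives $\|\phi^{x,n-q}-\mathrm{id}\|\le C\rho^{q/2}$.

Apply Lemma 3(1) once, and then Lemma 3(2) to the good pairs $(x,j)$ with $n-q<j<n$. We obtain
$$E(\phi^{x,n})\le C\rho^{q/2}\rho^{-(q-1)/4}\le C\rho^{q/4}.$$
Here $C$ depends on neither $q$ nor $n$. Choose $q$ with $C\rho^{q/4}\le\tau$. Then $(x,n)$ is good, a contradiction. This proves (7).

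Lemma 4 can now be iterated indefinitely inside $B_\rho$. It gives $b(\phi^{o,1})\le\rho^{j/2}$ for every $j$. So $\phi^{o,1}=e^v$ for some $v\in\mathfrak g$. ∎

*Proof of Theorem A.* Let $B\subset U$ be any ball on which $f$ is quasisymmetric. Put
$$K=\operatorname*{ess\,sup}_B|Df|^\nu/|\det Df|.$$
Choose points of differentiability $x_k\in B$ at which this ratio tends to $K$. Choose $\lambda_k>0$ such that $T_k=\delta_{\lambda_k}Df(x_k)$ has $|\det T_k|=1$. A subsequence converges to some $T\in G_0$ with $|\det T|=1$ and $|T|^\nu=K$.

For sufficiently small $r_k$, the maps $\phi_k=T^{-1}\delta_{\lambda_k}f_{x_k,r_k}$ converge uniformly to the identity on $B_3$. They are uniformly quasisymmetric. By the definition of $K$, they satisfy $|T(I+a)|^\nu\le KJ$. On the other hand, convexity gives $c>0$ with
$$|T(I+a)|^\nu\ge K+\nu|T|^{\nu-2}\langle T,Ta\rangle+cF(a).$$
So all the $\phi_k$ satisfy $(*)$ with the same $C_0$ and $\ell$. By Proposition 5, $f$ is an analytic diffeomorphism near $x_k$ for large $k$. This proves density.

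Finally, suppose $Df$ has an invertible essential limit $T$ at $x$. Then $a$ is uniformly small near $x$ for the map $T^{-1}f$, so all small balls near $x$ are good. The last paragraph of the proof of Proposition 5 applies, since it does not use $(*)$. ∎

## 4. Reduction of Theorem B

From now on $\mathfrak g$ is simple. Choose simple roots $\alpha_i$ of $\mathfrak g^{\mathbb C}$ such that $\mathfrak n^{\mathbb C}$ is spanned by positive root vectors. Let $S$ be the set of *crossed nodes*, those whose roots occur in $\mathfrak n^{\mathbb C}$.

Every element of $G_0$ extends to a graded automorphism of the prolongation $\mathfrak g$. Over $\mathbb C$ it is therefore the product of an element of the connected Levi group and a diagram automorphism preserving $S$.

By Lemma 1, a smooth contact diffeomorphism between domains of $\mathcal X$ induces an automorphism of $\mathfrak g$. This automorphism carries the isotropy algebra of each point to that of its image. So the diffeomorphism is the restriction of an element of $\widehat G$.

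Let $f:U\to U'$ be as in Theorem B. By Theorem A, after composing with an element of $\widehat G$, the interior $\Omega$ of the fixed point set of $f$ is nonempty. **Assume for contradiction that $\Omega\ne U$.**

Work in a chart around a point of $\partial\Omega\cap U$. Bony's theorem [B, Théorème 2.1] says that a closed set is invariant under a smooth vector field if that field is tangent, at each point of contact, to every Euclidean ball touching the set from outside. By Chow's theorem, $U\setminus\Omega$ is not locally invariant under all horizontal fields. So some ball in $\Omega$ touches $\partial\Omega$ at a point where its boundary is transverse to a horizontal field. Moving that point to $o$, we obtain a smooth function $\theta$ near $o$ with
$$o\notin\Omega,\qquad\theta(o)=0,\qquad\{\theta<0\}\subset\Omega,\qquad d\theta(o)|_{V_1}\ne0.\tag{9}$$

Let $\mathcal H=H^*(\mathfrak n,\mathbb C)$. Give covectors dual to $V_j$ weight $j$, and let $X_i,\xi^i$ be dual bases of $V_1,V_1^*$. The *Pansu pullback* of a form is $\phi_P^*\omega(x)=D\phi(x)^*\omega(\phi(x))$.

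**Lemma 6.** *Let $\phi$ be quasiconformal.*

1. *Let $\omega$ be a homogeneous closed left-invariant form, and $h$ a smooth function with $dh\wedge\omega=0$. Then the $\mathcal H$-valued function $u=[\phi_P^*(h\omega)]$ satisfies $\sum_i\xi^i\wedge X_iu=0$ in distributions.*
2. *Suppose $\phi:N\to N$ is the identity outside a compact subset of a Euclidean ball $\Delta$. Then, for every $c\in\mathcal H$, the average of $D\phi^*c$ over $\Delta$ is $c$.*

*Proof.* Let $\omega$ have degree $k$ and weight $q$. The Pullback Theorem of [KMX1] gives $\zeta\wedge d\phi_P^*(h\omega)=0$ for every closed left-invariant $\zeta$ of degree $\dim N-k-1$ and weight $\nu-q-1$. For reasons of weight, only horizontal derivatives contribute. Poincaré duality in $\mathcal H$ gives part 1.

Let $\omega,\zeta$ be closed left-invariant forms of complementary degrees and weights. The Approximation Theorem of [KMX1, KMX2] says that the centre-of-mass mollifications $\phi_t$ satisfy $\phi_t^*\omega\wedge\zeta\to\phi_P^*\omega\wedge\zeta$ in $L^1_{\rm loc}$. This mollification is local and leaves the identity map unchanged. So Stokes' theorem gives $\int_\Delta\phi_t^*\omega\wedge\zeta=\int_\Delta\omega\wedge\zeta$ for small $t$. Pass to the limit and use Poincaré duality. ∎

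We also use Holmgren's theorem. It says that a distributional solution of a determined linear system with analytic coefficients, if it vanishes on one side of a noncharacteristic hypersurface, vanishes near that hypersurface.

## 5. At least two crossed nodes

Assume $|S|\ge2$. This includes all complex $\mathfrak g$ and all Iwasawa groups of real rank at least two.

Grade $\mathfrak n^{\mathbb C}$ by $\mathbb Z^S$, using the coefficients of the crossed roots. Let $\epsilon_j$ be the basis of $\mathbb Z^S$. Then $V_1^{\mathbb C}=\bigoplus_{j\in S}W_j$, where $W_j$ has multidegree $\epsilon_j$ and is an irreducible $\mathfrak g_0^{\mathbb C}$-module.

Let $\mathfrak l_k$ be the subalgebra of $k$-degree zero, and let $\omega_k$ be the wedge product of a basis of its annihilator. This form is closed. Call its multidegree $\lambda_k$. The forms of maximal $k$-degree make up a direct summand of the cochain complex, isomorphic to the complex of $\mathfrak l_k$. Hence
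$$\xi\wedge[\omega_k]\ne0\qquad\text{for }0\ne\xi\in W_j^*,\ j\ne k.\tag{10}$$

The group $G_0$ permutes the lines $\mathbb C\omega_k$ through diagram automorphisms. Suppose $l\ne l'$ lie in one orbit. Then $l$ has a neighbour $n\ne l'$ in the Dynkin diagram. Otherwise its component would be $A_1$ or a fully crossed $A_2$, and these are not rigid. Both $\alpha_l$ and $\alpha_l+\alpha_n$ occur in $\mathfrak l_{l'}$, so the $l$-coordinate of $\lambda_l-\lambda_{l'}$ is at least two. Consequently the multidegrees $\lambda_l+\epsilon_j$, with $l$ in one orbit and $j\in S$, are pairwise distinct.

Let $h$ be a complex polynomial annihilated by $\mathfrak l_k$, so that $dh\wedge\omega_k=0$. Write $f_P^*(h\omega_k)=\sum_lc_l\omega_l$, with $l$ in the orbit of $k$. Separate the equation of Lemma 6(1) by multidegree and use (10). This gives
$$X(c_k-h)=0\qquad\text{for }X\in W_j,\ j\ne k.$$

By (9), we can fix $j$ and $X\in W_j$ with $X\theta(o)\ne0$. The function $c_k-h$ vanishes on $\Omega$. So for every $k\ne j$, Holmgren's theorem gives $c_k=h$ near $o$.

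Taking $h=1$ shows that $Df^*\omega_k=\omega_k$ near $o$. For general $h$ we therefore get $h\circ f=h$ near $o$. Finitely many such $h$ separate the cosets of $\exp\mathfrak l_k$ in $N^{\mathbb C}$. Thus, near $o$, the function $w$ of $f$ takes values in the subalgebra $\mathfrak m=\bigcap_{k\ne j}\mathfrak l_k$. In particular $w_1\in W_j$.

Apply (1) to $X\in W_i$ with $i\ne j$. Both $Xw$ and $aX=Xw_1$ lie in $\mathfrak m$, so $[w,X]\in\mathfrak m$. But $[w,X]$ has $i$-degree one, so it vanishes. Hence $w_1$ commutes with every $W_i$, $i\ne j$.

If the diagram is connected, then $[W_j,W_i]\ne0$ for a crossed node $i$ nearest to $j$. The centralizer of $W_i$ in $W_j$ is then a proper submodule, hence zero. If the diagram is disconnected, complex conjugation exchanges its two components, so $W_j$ contains no nonzero real vector.

In either case $w_1=0$ near $o$. Then (1) and $w(o)=0$ give $w=0$ near $o$, contradicting (9).

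## 6. One crossed node

Now $S=\{i\}$. Thus $\mathfrak g^{\mathbb C}$ is simple and $V_1$ is irreducible. We first turn $f$ into compactly supported maps. Write $G_0^\circ$ for the identity component of $G_0$.

**Lemma 7.** *Assume (9). Let $H\subset G_0$ be a closed subgroup not containing $G_0^\circ$. Then there is a quasiconformal $\phi:N\to N$, equal to the identity outside a compact set, such that $D\phi\notin H$ on a nonempty open set.*

*Proof.* We first show that finitely many translates of $\Omega$ cover a punctured neighbourhood of $o$. Let $\widehat P$ be the stabilizer of $o$ in $\widehat G$. It acts on $T_o\mathcal X=\mathfrak g/\mathfrak p\cong\mathfrak n$, and contains $\delta_t$ for all real $t\ne0$.

For $j\ge2$, no nonzero element of $\mathfrak g_{-j}$ commutes with $\mathfrak g_1$. This follows from $[\mathfrak g_1,\mathfrak g_{j-1}]=\mathfrak g_j$ and Killing duality. So the $\widehat P$-orbit of any nonzero tangent vector contains a vector $y$ with $y_1\ne0$. By irreducibility of $V_1$, we can arrange $d\theta(y_1)\ne0$. Then $d\theta(\delta_ty)<0$ for small $t$ of the appropriate sign.

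By compactness of the set of directions, there are $p_1,\dots,p_k\in\widehat P$ and a small Euclidean ball $\Delta$ about $o$ such that
$$\overline\Delta\subset\bigcap_jp_jU,\qquad\partial\Delta\subset\bigcup_jp_j\Omega.\tag{11}$$
These inclusions persist under small perturbations of the $p_j$ in $\widehat G$.

Since $o\notin\Omega$, Theorem A provides open sets $O$, arbitrarily near $o$, on which $f$ equals some $\gamma\in\widehat G\setminus\{1\}$. Choose $O$ close enough to $o$. Then there is a nonempty open set of tuples $(q_j)\in\prod_jGp_j$ that satisfy (11) in place of $(p_j)$ and have $o\in q_jO$ for all $j$.

Choose $Y'\in\mathfrak g$ with $Y=\gamma^{-1}Y'-Y'\ne0$, and put
$$Z=[\dots[q_1Y,q_2Y],\dots,q_kY].$$
As $(q_j)$ ranges over $\prod_jGp_j$, these vectors span $\mathfrak g$, because $\mathfrak g$ is simple. By analyticity they already span $\mathfrak g$ on our open set of tuples. So we can fix a tuple there for which the $\mathfrak g_0$-component $Z_0$ is not in the Lie algebra of $H$.

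Define
$$h_t=e^{-tY'}\circ f^{-1}\circ e^{tY'}\circ f.$$
As $t\to0$, these maps converge to the identity on compact subsets of $U$. For small $t$, they equal the identity on any given compact subset of $\Omega$. On any given compact subset of $O$, they equal an element $\exp(tY+O(t^2))$ of $G$.

Let $\phi_t$ be the iterated commutator of the maps $q_jh_tq_j^{-1}$. For small $t$ it is defined and quasiconformal near $\overline\Delta$. Near each point of $\partial\Delta$, one of these maps is the identity on a fixed neighbourhood, while all of them move points by $o(1)$. Hence $\phi_t$ is the identity near $\partial\Delta$. Its restriction to $\Delta$ therefore extends by the identity to a quasiconformal homeomorphism of $N$.

Near $o$, the map $\phi_t$ equals $\exp(t^kZ+O(t^{k+1}))\in G$. So
$$D\phi_t(o)=I+t^k\operatorname{ad}Z_0+O(t^{k+1}),$$
which lies outside $H$ for small $t\ne0$. By continuity the same holds near $o$. ∎

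It remains to find a closed subgroup $H\not\supset G_0^\circ$ such that every compactly supported quasiconformal map has derivative in $H$ almost everywhere. Call such an $H$ an *obstruction*. We have three ways to find one.

**Lemma 8.** *An obstruction exists in each of the following situations.*

1. *There are a nonzero $G_0$-invariant subspace $M\subset\mathcal H$ of positive weight and a covector $\xi\in(V_1^*)^{\mathbb C}$ such that $\xi\wedge$ is injective on $M$.*
2. *There is a real class $c\in\mathcal H$ whose line is not $G_0^\circ$-invariant and which satisfies $Qc\subset\mathbb R_{>0}c$. Here $Q$ is the normalizer in $G_0$ of a minimal parabolic subalgebra of $\mathfrak g_0$.*
3. *The algebra $\mathfrak g$ has real rank one.*

*Proof.* Let $\phi$ be compactly supported in a Euclidean ball $\Delta$.

(1) Injectivity is a Zariski open condition, so we may take $\xi$ real. For $0\ne c\in M$, the function $u=D\phi^*c-c$ is $M$-valued and compactly supported. It solves the system of Lemma 6(1). Compose this system with a left inverse of $\xi\wedge|_M$. The result is a determined system for which the level sets of $x\mapsto\xi(\log x)$ are noncharacteristic. By Holmgren's theorem, $u=0$. So the stabilizer of $c$ is an obstruction, since it does not contain the dilations.

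(2) This uses the positivity familiar from the theory of spherical representations. Let $K$ be a maximal compact subgroup of $G_0^\circ$. Since $G_0=KQ$, we have $G_0c\subset\mathbb R_{>0}Kc$.

Let $R$ be the unipotent radical of $Q$, and $R\sigma Q$ the dense Bruhat cell. The span of $G_0c$ is spanned by $R\sigma c$. The coefficient $\beta$ of the extreme weight vector $\sigma c$ is an $R$-invariant functional on this span. So $\beta$ is positive on $R\sigma Qc$ and nonnegative on $G_0c$. Its average over $K$ is a positive constant on $Kc$.

Thus $Kc$ lies in an affine hyperplane missing the origin. It also lies on a sphere for a $K$-invariant Euclidean norm. Hence $\mathbb R_{>0}c$ is an extreme ray of the convex cone generated by $G_0c$. By Lemma 6(2), $D\phi^*c\in\mathbb R_{>0}c$ almost everywhere. The stabilizer of this ray is an obstruction.

(3) Here $G_0$ is the product of a compact group and the dilations. Write $D\phi=\delta_\lambda k$ with $k$ in the compact group. Averaging over $\Delta$ gives
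$$1=\operatorname{avg}\frac{\operatorname{tr}(D\phi|_{V_1})}{\dim V_1}\le\operatorname{avg}\lambda\le(\operatorname{avg}\lambda^\nu)^{1/\nu}=1.$$
So $D\phi=I$ almost everywhere, and the trivial group is an obstruction. ∎

After removing the depth-one and contact nodes, the possibilities for $i$ are as follows, in Bourbaki's numbering.

| Type | (a) | (b) | (c) |
|---|---|---|---|
| $B_n$, $n\ge3$ | $3\le i\le n-2$ | $i=n-1\ge3$ | $i=n$ |
| $C_n$, $n\ge3$ | $2\le i\le n-2$ | | $i=n-1$ |
| $D_n$ | $3\le i\le n-2$ | | |
| $E_6$ | $3,4,5$ | | |
| $E_7$ | $2,\dots,6$ | | |
| $E_8$ | $1,\dots,7$ | | |
| $F_4$ | | $2$ | $3,4$ |
| $G_2$ | | | $1$ |

### Columns (a) and (b)

We verify Lemma 8(1), first for a subdiagram containing $i$. Let $\mathfrak n'\subset\mathfrak n^{\mathbb C}$ be the nilradical belonging to that subdiagram.

In column (a), $i$ is the vector node of a subdiagram $D_p$. We take $p=4$ for node 2 of $E_7$ and $E_8$, and $p=5$ for node 1 of $E_8$. Otherwise we take $D_3=A_3$, with $i$ in the middle. Then $\mathfrak n'=\mathbb C^{2p}$ is abelian. Let $M'$ be either the self-dual or the anti-self-dual $p$-forms. If $m\in M'$ and $\xi\wedge m=0$, then the Hodge star gives $\iota_\xi m=0$. Hence $\langle\xi,\xi\rangle m=0$. So $\xi\wedge$ is injective on $M'$ when $\xi$ is not null.

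In column (b), $i$ is the middle node of a subdiagram $B_3$. Then $\mathfrak n'$ is the Heisenberg algebra on $\mathbb C^2\otimes\mathbb C^3$. For a symmetric $3\times3$ matrix $T$, put $\sigma_T=\sum T_{kl}\,dx_k\wedge dy_l$. The symplectic form is $\sigma_I$. Let $M'$ be the five-dimensional space of classes $[\sigma_T]$, and let $\xi=dx_1+dy_2$.

Suppose $\xi\wedge\sigma_T=\xi'\wedge\sigma_I$. Then $\xi\wedge\xi'\wedge\sigma_I=0$, so $\xi'=t\xi$ by the Lefschetz isomorphism. Thus $\sigma_{T-tI}$ is divisible by $\xi$. If it were nonzero, $T-tI$ would have rank one, and $\xi$ would be a rank-one tensor, which it is not. So $\xi\wedge$ is injective on $M'$.

We now pass to $\mathfrak n$. Grade by the total coefficient of the simple roots outside the subdiagram. Then $H^*(\mathfrak n')$ is the part of $\mathcal H$ of degree zero, which is an extreme degree. Restriction $r:\mathcal H\to H^*(\mathfrak n')$ is the projection onto this part. The module $M'$ is irreducible for the Levi algebra of the subdiagram. So it generates an irreducible $\mathfrak g_0^{\mathbb C}$-module $M$ with $r(M)=M'$.

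Let $\xi$ be as above, and suppose $\xi\wedge m=0$ with $m\in M$. For $g$ near the identity in the complex Levi group, $r(g\xi)\wedge r(gm)=0$. Since injectivity is an open condition, $r(gm)=0$. If $m\ne0$, the vectors $gm$ span $M$, which is a contradiction. So $\xi\wedge$ is injective on $M$.

Finally, we need $M$ to be invariant under all of $G_0$. A nontrivial diagram automorphism fixes $i$ only in type $D_n$ and for node 4 of $E_6$. In these cases it also fixes a neighbour $j$ of $i$. Choose the subdiagram $A_3$ to contain $j$. Choose $M'$ to contain the product of the covectors dual to $\alpha_i$ and $\alpha_i+\alpha_j$. The automorphism preserves the line of this generator, and hence preserves $M$.

### Column (c)

By the classification of real forms, a real parabolic subalgebra of one of these types exists only when $\mathfrak g$ is split, or $\mathfrak g=\mathfrak{sp}(q+1,q)$, or $\mathfrak g=\mathfrak f_{4(-20)}$. Lemma 8(3) covers $\mathfrak f_{4(-20)}$ and $\mathfrak{sp}(2,1)$. For the rest we verify Lemma 8(2).

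For $\mathfrak{sp}(q+1,q)$ with $q\ge2$, we have $V_1=\mathbb H^q$, and $V_2$ consists of the skew-Hermitian matrices. All automorphisms of $\mathfrak g$ are inner. So $G_0=GL_q(\mathbb H)\cdot Sp(1)$, and $Q$ is connected. Taking the first coordinate and the $(1,1)$ entry is a retraction of $\mathfrak n$ onto the subalgebra $\mathbb H\oplus\operatorname{Im}\mathbb H$. The pullback $c$ of the volume class is therefore nonzero. Its line is preserved by a minimal parabolic subgroup, but not by $G_0$. As $Q$ is connected, it acts on this line by positive scalars.

Now let $\mathfrak g$ be split. There are no diagram automorphisms in these types. So $Q$ is the product of a unipotent group and the torus of homomorphisms from the root lattice to $\mathbb R^*$. It suffices to find an extreme weight vector in $\mathcal H$ whose weight lies in twice the root lattice and is not a multiple of the fundamental weight $\varpi_i$.

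We use Kostant's theorem [Ko]. Suppose the set
$$\Phi=\{\alpha_{i_1},\,s_{i_1}\alpha_{i_2},\,s_{i_1}s_{i_2}\alpha_{i_3},\dots\}$$
of a reduced word $s_{i_1}s_{i_2}\cdots$ consists of roots of $\mathfrak n$. Then the product of the corresponding covectors is a nonzero extreme weight vector in $\mathcal H$, of weight $-\sum\Phi$. By Poincaré duality, the same holds for the complement of $\Phi$ among the roots of $\mathfrak n$.

* For node $n$ of $B_n$, node $n-1$ of $C_n$ and node 3 of $F_4$, the root $\alpha_i$ is short and has a long neighbour $\alpha_j$. The word $s_is_js_i$ gives $\sum\Phi=4\alpha_i+2\alpha_j$. This is not a multiple of $\varpi_i$, which involves every simple root.
* For $G_2$, the word $s_1s_2s_1$ gives $\sum\Phi=6\alpha_1+2\alpha_2$, whereas $\varpi_1=2\alpha_1+\alpha_2$.
* For node 4 of $F_4$, the word $s_4s_3s_2s_1$ gives $\sum\Phi=(1,2,5,6)$ in the basis of simple roots. The sum of all roots of $\mathfrak n$ is $11\varpi_4=(11,22,33,22)$. So the complement has sum $(10,20,28,16)$, which is even and is not a multiple of $\varpi_4$.

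Thus an obstruction exists in every case, contradicting Lemma 7. Together with Section 5, this shows that $\Omega=U$ and proves Theorem B. ∎
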